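\documentclass[11pt,a4paper]{article}

\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}

\title{Tango Curves and the Positivity \\
of Witten's Spin Intersection Numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{conj}[prop]{Conjecture}
\newtheorem{prob}[prop]{Problem}
\newtheorem*{case}{Case}

\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\newtheorem*{conv}{Convention and Notation}

\theoremstyle{remark}
\newtheorem{ex}[prop]{Example}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\EE}{\mathcal E}
\newcommand{\NN}{\mathcal N}
\newcommand{\MM}{\mathcal M}
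\newcommand{\TT}{\mathcal T}
\newcommand{\cA}{\mathcal A}
\newcommand{\mm}{\mathfrak m}
\newcommand{\Mb}{\overline{\mathcal M}}
\newcommand{\End}{\mathop{\mathcal End}\nolimits}
\newcommand{\im}{\mathop{\rm im}\nolimits}
\newcommand{\ra}{\rightarrow}
\newcommand{\wt}{\widetilde}

\begin{document}
\maketitle

\begin{abstract}
We prove that, for an odd prime $p$, Witten's $p$-spin class is a positive
multiple of the class of the moduli space of pointed Tango curves in
characteristic $p$. Hence all $p$-spin intersection numbers are
nonnegative. In positive genus, we determine when this moduli space is
nonempty, and show that every $p$-spin intersection number allowed by the
dimension constraint is strictly positive.
\end{abstract}

\section{Introduction}\label{S1}

For an integer $r\geq 2$ and a sequence $a=(a_1,\dots,a_n)$ with
$0\leq a_i\leq r-2$, Witten \cite{wi} has introduced a cohomology class
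$W^r_{g,n}(a)$ on the moduli space $\Mb_{g,n}$ of stable pointed curves.
Its complex degree is
\[ D=D_g(a)=\frac{(r-2)(g-1)+\sum a_i}{r}, \]
and it is zero unless $D$ is a nonnegative integer. He conjectured that the
$r$-spin intersection numbers
\[ \langle\tau_{d_1,a_1}\cdots\tau_{d_n,a_n}\rangle_g
=\int_{\Mb_{g,n}}W^r_{g,n}(a)\,\psi_1^{d_1}\cdots\psi_n^{d_n} \]
are governed by the Gelfand-Dickey hierarchy, and this has been proved by
Faber, Shadrin and Zvonkine \cite{fsz}.

For $r=2$, Witten's class is the fundamental class, and these numbers are
positive. For $r\geq 3$, it is a virtual class, constructed algebraically
by Polishchuk and Vaintrob \cite{pv} and by Chiodo \cite{ch}. Neither these
constructions nor the known recursions (cf.\ \cite{lvx}) make the sign of
the numbers visible. Pandharipande, Pixton and Zvonkine \cite{ppz19} have
expressed the numbers of genus zero without $\psi$-classes as positive
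multiples of dimensions of spaces of $\mathfrak{sl}_2$-invariants. As far
as we know, it has remained open, for each $r\geq 3$, whether all the
$r$-spin numbers are nonnegative, which of them vanish, and whether
Witten's class is the class of an actual locus of curves.

We answer the first and the last question for prime $r$, and the second
for prime $r$ in positive genus, by means of a pathology in characteristic
$p=r$. A Tango structure on a smooth projective curve is given by a nonzero
exact rational differential $df$ whose divisor is divisible by $p$. Such
differentials were studied by Tango \cite{ta}, and Raynaud \cite{ra} has
used them to construct counterexamples to the Kodaira vanishing theorem.
More generally, on a pointed curve $(C,x_1,\dots,x_n)$ we may require
\[ (df)\equiv a_1x_1+\cdots+a_nx_n \pmod p. \]
Wakabayashi \cite{wa20} has extended this notion to stable pointed curves,
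has shown that the resulting moduli stacks are smooth and proper, though
possibly empty, and has computed their dimensions. For $n=0$, Hoshi
\cite{ho} has shown that they are nonempty whenever $p$ divides $g-1$.
We denote these stacks by $\TT_{g,n}(a)$ (see Definition \ref{2.5}).

Our main theorem computes their classes and decides their nonemptiness
in positive genus.

\begin{thm}\label{1.1}
Let $r=p$ be an odd prime, and let $\rho:\TT_{g,n}(a)\ra\Mb_{g,n}$ be the
forgetful morphism in characteristic $p$.

(i) We have $\rho_*[\TT_{g,n}(a)]=p^D\,W^p_{g,n}(a)$ in $H^*(\Mb_{g,n})$.

(ii) If $g\geq 1$, then $\TT_{g,n}(a)$ is nonempty if and only if
$\sum a_i\equiv 2g-2\pmod p$.
\end{thm}

The rational cohomology of $\Mb_{g,n}$ does not depend on the
characteristic, so Theorem \ref{1.1} has the following consequence over
the complex number field.

\begin{thm}\label{1.2}
Let $r$ be an odd prime and $n\geq 1$. Then
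$\langle\tau_{d_1,a_1}\cdots\tau_{d_n,a_n}\rangle_g\geq 0$ holds for all
$g\geq 0$, $d_i\geq 0$ and $0\leq a_i\leq r-2$. If $g\geq 1$, then this
number is strictly positive if and only if $D+\sum d_i=3g-3+n$.
\end{thm}

Our method needs $r$ to be the characteristic of a field, and it says
nothing about composite $r$. It is natural to expect the following.

\begin{conj}\label{1.3}
Theorem \ref{1.2} holds for every integer $r\geq 2$.
\end{conj}

The proof of Theorem \ref{1.1} does not compare the two constructions
directly. We show that Tango structures deform freely along the smoothing
of nodes, so that the classes $\rho_*[\TT_{g,n}(a)]$ form a cohomological
field theory. Its labels are $0,\dots,p-2$, since an exact differential
never has order congruent to $-1$ modulo $p$. Then we apply the
characterization of Witten's class in \cite{ppz15}, which rests on
Teleman's classification \cite{te}. Field theories have been obtained from
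connections with zero $p$-curvature before, in Wakabayashi's work on
dormant opers \cite{wa22}.

The theorem also gives information in the other direction. We count the
rigid configurations of points on $\PP^1$ which carry an exact differential
of given type, and we show that Tango's upper bound for his invariant is
attained in every genus (see Corollaries \ref{4.2} and \ref{4.5}).

In \S \ref{S2}, we state the known results which we use, and define Tango
structures in families. In \S \ref{S3}, we study their moduli stacks.
The main theorems are proved in \S \ref{S4}.

\begin{conv}
From now on, {\it $r=p$ is an odd prime, and we work over an algebraically
closed field $k$ of characteristic $p$}. We always assume $2g-2+n>0$.
A type is a sequence of integers in $\{0,\dots,p-2\}$. We fix a prime
$\ell\neq p$, an embedding $\Q_\ell\subset\C$ and a trivialization of the
Tate twist, and write $H^*$ for $\ell$-adic cohomology tensored with $\C$.
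Since $\Mb_{g,n}$ is smooth and proper over $\Z$, we may identify
$H^*(\Mb_{g,n})$ with the singular cohomology of the complex moduli space.
This is compatible with Chern classes, with integration, and with pulling
back by the gluing and forgetful morphisms.
\end{conv}

\section{Preliminaries}\label{S2}

\begin{defn}\label{2.1}
A homogeneous cohomological field theory is a collection of classes
$\Omega_{g,n}(a)\in H^{2D_g(a)}(\Mb_{g,n})$, indexed by all $g$, $n$ and
types $a$, which are zero unless $D_g(a)$ is a nonnegative integer, and
which satisfy the following conditions:

(i) They are equivariant under permutations of the marked points.

(ii) For the gluing morphisms $q:\Mb_{g-1,n+2}\ra\Mb_{g,n}$ and
$s:\Mb_{g',n'+1}\times\Mb_{g'',n''+1}\ra\Mb_{g,n}$, we have
\begin{eqnarray*}
q^*\Omega_{g,n}(a) & = & \sum_{b=0}^{p-2}\Omega_{g-1,n+2}(a,b,p-2-b), \\
s^*\Omega_{g,n}(a',a'') & = & \sum_{b=0}^{p-2}\Omega_{g',n'+1}(a',b)\otimes
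\Omega_{g'',n''+1}(a'',p-2-b).
\end{eqnarray*}

(iii) For the forgetful morphism $\pi:\Mb_{g,n+1}\ra\Mb_{g,n}$, we have
$\pi^*\Omega_{g,n}(a)=\Omega_{g,n+1}(a,0)$. Furthermore,
$\Omega_{0,3}(b,p-2-b,0)=1$ holds for any $b$.
\end{defn}

The following characterization is \cite[Theorem 3]{ppz15}, combined with
the uniqueness in genus zero which is explained in the introduction of that
paper. It is deduced there from \cite{te}, and this argument applies to
classes with complex coefficients.

\begin{thm}[Pandharipande-Pixton-Zvonkine]\label{2.2}
Witten's class $W^p$ is the unique homogeneous cohomological field theory
$\Omega$ such that
\[ \Omega_{0,3}(a_1,a_2,a_3)=1 \ \mbox{ if } a_1+a_2+a_3=p-2, \qquad
\int_{\Mb_{0,4}}\Omega_{0,4}(1,1,p-2,p-2)=\frac{1}{p}. \]
\end{thm}

We also need the following evaluation \cite[Theorem 2]{ppz19}. Here $V_c$
denotes the irreducible representation of $\mathfrak{sl}_2(\C)$ of
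dimension $c+1$.

\begin{thm}[Pandharipande-Pixton-Zvonkine]\label{2.3}
If $D_0(a)=n-3$, i.e.\ if $\sum a_i=(n-2)p-2$, then
\[ \int_{\Mb_{0,n}}W^p_{0,n}(a)=\frac{(n-3)!}{p^{n-3}}
\dim\big(V_{p-2-a_1}\otimes\cdots\otimes V_{p-2-a_n}\big)^{\mathfrak{sl}_2}.
\]
\end{thm}

The next result is contained in \cite[Theorem 0.4]{ke}, where $\psi_i$
appears as the log dualizing sheaf of the universal curve over
$\Mb_{g,n-1}$. The remaining cases $(g,n)=(0,3)$ and $(1,1)$ are trivial.

\begin{thm}[Keel]\label{2.4}
Each class $\psi_i$ is nef on the coarse moduli space of $\Mb_{g,n}$, and it
is big on every irreducible closed subvariety which is not contained in
the boundary.
\end{thm}

Let $(C\ra S,x_1,\dots,x_n)$ be a stable pointed curve over a $k$-scheme
$S$. Put
\[ \omega=\omega_{C/S}(x_1+\cdots+x_n), \qquad T=\omega^{-1}. \]
The sections of $T$ act on $\OO_C$ as $\OO_S$-derivations. In \'etale or
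formal coordinates, $T$ is generated by $\partial_u$ at an unmarked smooth
point, by $u\partial_u$ along a marked section $u=0$, and by
$u\partial_u-v\partial_v$ at a node $uv=t$. The $p$-th power of the first
derivation is zero, and the other two are equal to their $p$-th powers.
Hence $T$ is closed under $p$-th powers by Hochschild's formula.

By a connection on a vector bundle $\EE$, we mean an $\OO_S$-linear map
$\nabla:\EE\ra\EE\otimes\omega$ satisfying the Leibniz rule. Its
$p$-curvature $\xi\mapsto\nabla_\xi^p-\nabla_{\xi^p}$ is a global section of
$\End(\EE)\otimes\omega^p$. Indeed, the required linearity holds on the
unmarked smooth locus by \cite[\S 5]{ka}, and this locus is schematically
dense in $C$. For the same reason, the vanishing of the $p$-curvature can
be checked on this locus.

\begin{defn}\label{2.5}
For a connection $\nabla$ on $T$, we define a connection $\wt\nabla$ on
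$\EE=T\oplus\OO_C$ by
\[ \wt\nabla_\xi(\zeta,\varphi)=(\nabla_\xi\zeta+\varphi\,\xi,\ \xi(\varphi)).
\]
We call $\nabla$ a Tango structure if the $p$-curvature of $\wt\nabla$ is
zero. It is said to be of type $a$ if the residue of $\nabla$ along $x_i$
is $a_i+1$ for each $i$. We denote by $\TT_{g,n}(a)$ the stack of stable
$n$-pointed curves of genus $g$ with a Tango structure of type $a$.
\end{defn}

Up to conventions, this is the description by dormant Miura opers in
\cite{wa20}. Let us write it out. Let $\delta$ be a local generator of $T$
with $\delta^p=c\,\delta$, and put
\[ \nabla_\delta\delta=\gamma\,\delta, \qquad P=\delta+\gamma. \]
Then $\wt\nabla_\delta(h\delta,\varphi)=((Ph+\varphi)\delta,\delta\varphi)$.
Applying the $p$-curvature to $(h\delta,0)$ and to $(0,1)$, we see that
$\nabla$ is a Tango structure if and only if
\begin{eqnarray}
P^p=cP, \qquad P^{p-1}(1)=c. \label{e1}
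\end{eqnarray}
Along a marked section we may take $\delta=u\partial_u$ and $c=1$. Then the
residue is $\gamma|_{u=0}$, and its $(p-1)$-th power is $1$ by (\ref{e1}).
Thus the residues are locally constant functions on $S$ with values in
$\F_p^*$, and any Tango structure has a type locally on $S$.

For smooth curves, we recover the classical notion (cf.\ \cite{ta,wa20}).

\begin{lem}\label{2.6}
Let $C$ be a smooth pointed curve over $k$. Then the Tango structures of
type $a$ on $C$ correspond bijectively to the nonzero exact rational
differentials $df$ with $(df)\equiv\sum a_ix_i\pmod p$, taken up to
multiplication by $p$-th powers of nonzero rational functions.
\end{lem}

\begin{proof}
A nonzero rational vector field $\zeta$ is horizontal for a unique rational
connection $\nabla$ on $T$, and $\nabla$ determines $\zeta$ up to $p$-th
powers. Assume that the differential dual to $\zeta$ has order $m$ at a
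point with local parameter $u$. Then $u\partial_u=\varphi u^{m+1}\zeta$ for
a unit $\varphi$, so that $\gamma=m+1+u\varphi'/\varphi$ for
$\delta=u\partial_u$. Hence $\nabla$ is a connection on $T$ with residues
$a_i+1$ if and only if the divisor of the dual differential is congruent to
$\sum a_ix_i$ modulo $p$.

If the dual differential is $df$, then $(\zeta,0)$ and $(-f\zeta,1)$ are
horizontal for $\wt\nabla$, so the $p$-curvature is zero. Conversely, let
$\nabla$ be a Tango structure. By Cartier's theorem
\cite[Theorem 5.1]{ka}, there are horizontal rational sections
$(\zeta,0)\neq 0$ and $(-f\zeta,1)$ of $\EE$. The equality
$\wt\nabla_\zeta(-f\zeta,1)=0$ means $\zeta(f)=1$, i.e.\ $\zeta$ is dual
to $df$.
\end{proof}

\begin{ex}\label{2.7}
On $\PP^1$, a differential is determined up to $p$-th powers by its divisor
modulo $p$. For a polynomial $h$, the differential $h(x)dx$ is exact if and
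only if no monomial $x^{jp-1}$ occurs in $h$.

(i) Assume $a_1+a_2+a_3=p-2$. Then $x^{a_1}(x-1)^{a_2}dx$ is exact. Hence
$(\PP^1,0,1,\infty)$ has exactly one Tango structure of type $a$.

(ii) The differential $(x-1)(x-\lambda)x^{p-2}dx$ is exact if and only if
$\lambda=-1$. Hence $(\PP^1,1,\lambda,0,\infty)$ has exactly one Tango
structure of type $(1,1,p-2,p-2)$ if $\lambda=-1$, and has none otherwise.
\end{ex}

\section{The moduli space of Tango curves}\label{S3}

The results in this section are essentially due to Wakabayashi
\cite{wa20}. Since the main theorem depends on the exact scheme structure
along the boundary, we give complete proofs in our setting.

\begin{prop}\label{3.1}
The morphism $\rho:\TT_{g,n}(a)\ra\Mb_{g,n}$ is representable and finite.
\end{prop}

\begin{proof}
Let $C\ra S$ be a stable pointed curve with $S$ of finite type over $k$.
The functor of global sections of a vector bundle on $C$ is represented by
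an affine $S$-scheme of finite type \cite[7.7.6]{ega}. In particular, the
vanishing of a section is a closed condition on the base. Connections on
$T$ are splittings of its Atiyah extension, and the $p$-curvature and the
residues commute with base change. Hence $\rho$ is affine and of finite
type.

It remains to verify the valuative criterion of properness. Let $C$ be a
stable pointed curve over a discrete valuation ring with uniformizer
$\varpi$, and $\nabla$ a Tango structure on its generic fibre. Let
$U\subset C$ be an affine open set on which $T$ has a generator $\delta$.
Write $\gamma=\varpi^{-m}\gamma_0$ with $\gamma_0\in\OO(U)$ and $m\geq 0$
minimal. By (\ref{e1}), we have
\[ (\varpi^m\delta+\gamma_0)^{p-1}(1)=\varpi^{m(p-1)}c. \]
If $m>0$, then $\gamma_0^{p-1}\equiv 0\pmod\varpi$. Since the special fibre
is reduced, $\varpi$ divides $\gamma_0$, which contradicts the minimality
of $m$. Thus $\nabla$ extends to $C$. By flatness, the extension is a Tango
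structure of the same type.
\end{proof}

\begin{prop}\label{3.2}
The pull-backs of $\TT_{g,n}(a)$ by the gluing morphisms $q$ and $s$ are
isomorphic to
\[ \coprod_{b=0}^{p-2}\TT_{g-1,n+2}(a,b,p-2-b) \quad\mbox{and}\quad
\coprod_{b=0}^{p-2}\TT_{g',n'+1}(a',b)\times\TT_{g'',n''+1}(a'',p-2-b) \]
respectively, where $a=(a',a'')$ in the second case.
\end{prop}

\begin{proof}
Let $C\ra S$ be obtained from a possibly disconnected pointed curve
$C^\nu\ra S$ by identifying two marked sections $u=0$ and $v=0$. The sheaf
$T$ of $C$ pulls back to that of $C^\nu$, and its generator at the node
pulls back to $(u\partial_u,-v\partial_v)$. Consider a connection on $C^\nu$
with coefficients $\gamma_1$ and $\gamma_2$ with respect to $u\partial_u$
and $v\partial_v$. Its coefficient with respect to
$(u\partial_u,-v\partial_v)$ is $(\gamma_1,-\gamma_2)$, which is a function
on $C$ if and only if $\gamma_1|_{u=0}+\gamma_2|_{v=0}=0$. Thus the
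connections on $C$ correspond to the connections on $C^\nu$ with opposite
residues along the two sections.

This correspondence preserves Tango structures, since the $p$-curvature can
be tested on the unmarked smooth locus. For a Tango structure, the two
residues are $b+1$ and $p-1-b$ for a locally constant function
$b:S\ra\{0,\dots,p-2\}$, which gives the assertion.
\end{proof}

Next we give a local normal form. Let $A$ be an Artinian local $k$-algebra
with residue field $k$, $C$ a stable pointed curve over $A$, and $(R,\mm)$
the complete local ring of $C$ at a closed point $z$. Write
\[ R=A[[u]],\ \ \delta=u\partial_u \qquad\mbox{or}\qquad
R=A[[u,v]]/(uv-t),\ \ \delta=u\partial_u-v\partial_v, \]
where $u=0$ is the marked section if $z$ is marked. For a unit $w\in R$, we
denote by $\delta_w$ the derivation which is defined in the same way by the
coordinates $uw$ and $vw^{-1}$.

\begin{lem}\label{3.3}
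Let $\nabla$ be a Tango structure on $C$. Then there is an integer
$1\leq e\leq p-1$, which is $1$ if $z$ is an unmarked smooth point, and a
unit $w\in R$ such that
\begin{eqnarray}
\nabla_{\delta_w}\delta_w=e\,\delta_w. \label{e2}
\end{eqnarray}
The unit $w$ is given by a formula which is compatible with passing to
quotients of $A$. Conversely, for any such $e$ and any unit $w$, the
equality (\ref{e2}) defines a connection on $T\otimes R$ for which the
$p$-curvature of $\wt\nabla$ is zero.
\end{lem}

\begin{proof}
Put $\nabla_\delta\delta=\gamma\delta$ and $P=\delta+\gamma$. If $z$ is an
unmarked smooth point, then $\delta$ generates $T$ only after inverting
$u$, and we have
\begin{eqnarray}
\nabla_\delta\delta=\delta+u^2\nabla_{\partial_u}\partial_u. \label{e3}
\end{eqnarray}
So in this case, the connections on $T\otimes R$ correspond to the elements
$\gamma\in 1+uR$. In all cases we have $\gamma\in R$, and the Tango
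condition is (\ref{e1}) with $c=1$. It is satisfied by $P=\delta+e$, and
applying this in the new coordinates proves the last assertion.

Since $\delta(R)\subset\mm$, it follows from (\ref{e1}) that
$\gamma\equiv e\pmod\mm$ for some $1\leq e\leq p-1$. Put
\[ h=1-(P-e)^{p-1}(1). \]
Then $h\equiv 1\pmod\mm$, and $(P-e)^p=P-e$ gives $Ph=eh$. Hence
$P(h\varphi)=h\cdot(\delta+e)\varphi$ holds for any $\varphi\in R$, and the
equality $P^{p-1}(1)=1$ becomes $(\delta+e)^{p-1}(h^{-1})=h^{-1}$. Therefore
the element $y=e\,(\delta+e)^{p-2}(h^{-1})$ satisfies
\[ (\delta+e)y=e\,h^{-1}, \qquad y\equiv 1\pmod\mm. \]
Let $w\equiv 1\pmod\mm$ be the $e$-th root of $y$. Then
\[ \frac{\delta(uw)}{uw}=1+\frac{\delta y}{ey}=\frac{1}{hy}, \]
so that $\delta_w=hy\,\delta$. Finally, we have
\[ \nabla_{\delta_w}\delta_w=hy\cdot P(hy)\,\delta
=hy\cdot h\,((\delta+e)y)\,\delta=e\,\delta_w. \qedhere \]
\end{proof}

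\begin{thm}\label{3.4}
If $\TT_{g,n}(a)$ is nonempty, then $D$ is a nonnegative integer,
$\TT_{g,n}(a)$ is smooth of pure dimension $3g-3+n-D$, and the locus of
smooth curves is dense in it.
\end{thm}

\begin{proof}
Let $A'\ra A$ be a surjection of Artinian local $k$-algebras with residue
field $k$, whose kernel is a one-dimensional space $k\varepsilon$. Let
$(C,\nabla)$ be an object of $\TT_{g,n}(a)$ over $A$ with closed fibre
$(C_0,\nabla_0)$, and let $C'$ be any lifting of the pointed curve $C$ to
$A'$. In this proof, $T$, $\omega$ and $\EE$ denote the sheaves on $C_0$.

On an affine open set, the liftings $\nabla'$ of $\nabla$ to a connection on
$C'$ form a torsor under the sections of $\omega$. The $p$-curvature
attached to $\nabla'+\varepsilon\beta$ is of the form
$\varepsilon(\sigma+\Phi(\beta))$, where $\sigma$ does not depend on
$\beta$, and $\Phi:\omega\ra\End(\EE)\otimes\omega^p$ is the linearization
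of the $p$-curvature at $\nabla_0$. For a section $\xi$ of $T$, the
automorphism $1+\varepsilon\xi$ of $C'$ changes $\nabla'$ by
$\varepsilon\Lambda(\xi)$, where, up to sign,
\[ \Lambda:T\ra\omega, \qquad \Lambda(\xi)=d(\nabla_0\xi), \]
and we regard $\nabla_0\xi$ as a section of $T\otimes\omega=\OO_{C_0}$. It
suffices to check this formula at an unmarked smooth point. There, by Lemma
\ref{3.3} and (\ref{e3}), we may choose a coordinate $u$ with
$\nabla_0\partial_u=0$, and the substitution $u\mapsto u+\varepsilon h$
changes the connection form by $\pm\varepsilon h''du$.

Both $\Phi$ and $\Lambda$ commute with multiplication by $p$-th powers.
Hence they are homomorphisms of coherent sheaves on the Frobenius twist
$C_0^{(p)}$, after pushing forward by the relative Frobenius morphism $F$.
We claim that
\begin{eqnarray}
\sigma\in\im\Phi, \qquad \ker\Phi=\im\Lambda. \label{e4}
\end{eqnarray}
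By faithful flatness, we may verify (\ref{e4}) after completing at a closed
point. Choose coordinates on $C'$, and put $\nabla$ into the form
(\ref{e2}). Any lifting of $w$ to $A'$ defines a lifting of $\nabla$ which
satisfies the Tango condition, so that $\sigma\in\im\Phi$. The proof of
Lemma \ref{3.3} applies to any two such formal liftings, and gives units
$w_1$ and $w_2$ which agree over $A$. Write $w_2=w_1(1+\varepsilon h)$. Then
the automorphism $1+\varepsilon h\delta$ carries the first system of normal
coordinates to the second, hence identifies the two liftings. Thus
$\ker\Phi\subset\im\Lambda$, and the other inclusion is obvious.

Cover $C_0$ by two affine open sets $U_1$ and $U_2$. By (\ref{e4}), $\nabla$
lifts to a Tango structure on each $C'|_{U_i}$, and on the affine open set
$U_1\cap U_2$ these two liftings are identified by an automorphism
$1+\varepsilon\xi$. Regluing by this automorphism, we obtain a lifting
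$(C'',\nabla'')$ of $(C,\nabla)$ to $A'$. Hence $\TT_{g,n}(a)$ is smooth.
Moreover, $C''$ and $C'$ induce the same deformation of each node. Take
$A=k$ and a first order deformation $C'$ which is nontrivial at a given node
(cf.\ \cite[\S 1]{dm}). It follows that the smoothing parameter of this node
has nonzero differential on $\TT_{g,n}(a)$. Therefore the locus of smooth
curves is dense.

It remains to compute the tangent space when $C_0$ is smooth. By (\ref{e4}),
the first order deformations of $(C_0,\nabla_0)$ are locally trivial, so
they are classified by $H^1(\cA)$, where $\cA=\ker\Lambda$. We have the
following exact sequence on $C_0^{(p)}$:
\[ 0\ra\NN\ra\cA\stackrel{\nabla_0}{\longrightarrow}\OO_{C_0^{(p)}}\ra 0, \]
where $\NN$ is the sheaf of horizontal sections of $T$. The last map is
surjective since $\nabla_0(u\partial_u)=e\neq 0$ in a normal coordinate $u$.
In such a coordinate, $\NN$ is generated by $\partial_u$ at an unmarked
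point, and by $u^{p-1-a_i}\cdot u\partial_u$ at $x_i$. Thus $\NN$ is a line
bundle with $F^*\NN\cong T(-\sum(p-1-a_i)x_i)$, and
\[ \deg\NN=\frac{2-2g+\sum a_i}{p}-n=D-(g-1)-n. \]
In particular, $D$ is an integer. Since $H^0(\cA)\subset H^0(T)=0$, we have
\[ h^1(\cA)=-\deg\NN+2(g-1)=3g-3+n-D. \]
Finally, $D\geq 0$ holds because $\rho$ is finite.
\end{proof}

\section{Proofs of the main theorems}\label{S4}

We first prove Theorem \ref{1.1} (i), in the following form.

\begin{thm}\label{4.1}
Put $\Omega_{g,n}(a)=p^{-D}\rho_*[\TT_{g,n}(a)]$, which is understood to be
zero if $\TT_{g,n}(a)$ is empty. Then $\Omega$ is a homogeneous
cohomological field theory, and $\Omega=W^p$.
\end{thm}

\begin{proof}
By Proposition \ref{3.1} and Theorem \ref{3.4}, the class $\Omega_{g,n}(a)$
is well-defined and has the required degree. The condition (i) of
Definition \ref{2.1} is obvious.

To verify (ii), note that
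\begin{eqnarray}
D_g(a)=D_{g-1}(a,b,p-2-b)=D_{g'}(a',b)+D_{g''}(a'',p-2-b). \label{e5}
\end{eqnarray}
The gluing morphisms are unramified morphisms of codimension one between
smooth Deligne-Mumford stacks. By Proposition \ref{3.2}, Theorem \ref{3.4}
and (\ref{e5}), the pull-back of $\TT_{g,n}(a)$ by either of them is smooth
of pure dimension $3g-4+n-D$, or empty. Hence the Gysin pull-back of
$[\TT_{g,n}(a)]$ is the fundamental class of the disjoint union in
Proposition \ref{3.2}. Since Gysin pull-back commutes with proper
push-forward \cite{vi}, the classes $\rho_*[\TT_{g,n}(a)]$ satisfy (ii). By
(\ref{e5}) again, so do the classes $\Omega_{g,n}(a)$.

To verify the first part of (iii), consider a family of smooth pointed
curves with an additional marked section $x$. By (\ref{e3}), a connection on
$T(-x)$ with residue $1$ along $x$ is the same as a connection on $T$
without pole along $x$. Hence the stacks
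\[ \TT_{g,n+1}(a,0) \quad\mbox{and}\quad
\TT_{g,n}(a)\times_{\Mb_{g,n}}\Mb_{g,n+1} \]
are isomorphic over $\MM_{g,n+1}$. By Theorem \ref{3.4} and the flatness of
$\pi$, the preimage of $\MM_{g,n+1}$ is dense in both of them. Thus they
define the same cycle on $\Mb_{g,n+1}$. Since $D_g(a,0)=D_g(a)$, we have
$\Omega_{g,n+1}(a,0)=\pi^*\Omega_{g,n}(a)$.

Finally, if $g=0$ and $D=n-3$, then $\TT_{0,n}(a)$ is a finite reduced
scheme lying over $\MM_{0,n}$ by Theorem \ref{3.4}. Therefore Example
\ref{2.7} (i) gives $\Omega_{0,3}(a)=1$ for $a_1+a_2+a_3=p-2$, which
includes the second part of (iii). The type $(1,1,p-2,p-2)$ has $D=1$, so
Example \ref{2.7} (ii) gives
\[ \int_{\Mb_{0,4}}\Omega_{0,4}(1,1,p-2,p-2)=\frac{1}{p}. \]
By Theorem \ref{2.2}, we conclude $\Omega=W^p$.
\end{proof}

\begin{cor}\label{4.2}
Let $a$ be a type with $\sum a_i=(n-2)p-2$. Up to automorphisms of $\PP^1$,
the number of ordered $n$-tuples of distinct points $x_i\in k$ such that
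$\prod(x-x_i)^{a_i}dx$ is exact is equal to
\[ (n-3)!\,
\dim\big(V_{p-2-a_1}\otimes\cdots\otimes V_{p-2-a_n}\big)^{\mathfrak{sl}_2}.
\]
In particular, $\TT_{0,n}(a)$ is nonempty if and only if $a_i\geq n-3$ holds
for all $i$.
\end{cor}

\begin{proof}
By Lemma \ref{2.6} and Theorem \ref{3.4}, this number is the length of
$\TT_{0,n}(a)$, which is given by Theorems \ref{4.1} and \ref{2.3}. The sum
of the weights $p-2-a_i$ is the even number $2(p-n+1)$. By the
Clebsch-Gordan rule, there is a nonzero invariant if and only if each weight
is at most $p-n+1$.
\end{proof}

\begin{ex}\label{4.3}
Let us compare these formulas with some classical counts.

(i) For $n=4$ and $a_i=(p-1)/2$, the differential is a $p$-th power multiple
of the invariant differential on the elliptic curve branched over the four
points. Corollary \ref{4.2} gives $(p-1)/2$, which is the number of
supersingular Legendre parameters.

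(ii) For $n=p+1$ and $a_i=p-2$, Corollary \ref{4.2} gives $(p-2)!$. This is
the number of orderings of $\PP^1(\F_p)$ modulo ${\rm PGL}_2(\F_p)$, and
they all carry the exact differential $d(1/(x^p-x))$. Hence there is no
other configuration.
\end{ex}

Next we prove Theorem \ref{1.1} (ii) by gluing the rational curves given by
Corollary \ref{4.2}.

\begin{thm}\label{4.4}
Assume $g\geq 1$. Then $\TT_{g,n}(a)$ is nonempty if and only if
$\sum a_i\equiv 2g-2\pmod p$.
\end{thm}

\begin{proof}
The congruence means that $D$ is an integer, so it is necessary by Theorem
\ref{3.4}. To prove the converse, we first assume $g=1$ and use induction on
$n\geq 1$. Put $\mu_i=p-1-a_i$, so that $1\leq\mu_i\leq p-1$ and $p$ divides
$\sum(\mu_i+1)$. There are two cases according to the size of $\sum\mu_i$.

\begin{case}[A]
Assume $\sum\mu_i\leq p-1$. This includes the case $n=1$.
\end{case}

Since $0<\sum(\mu_i+1)\leq 2p-2$, we have $\sum(\mu_i+1)=p$. Hence
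$2n\leq p$, $\sum a_i=(n-1)p$, and
$a_i=\sum_{l\neq i}(\mu_l+1)\geq n-1$. Thus $(a,n-1,p-1-n)$ is a type of
length $n+2$ with sum $np-2$, all of whose entries are at least $n-1$. By
Corollary \ref{4.2}, there is a rational curve with a Tango structure of
this type. Identifying the last two marked points, we obtain a point of
$\TT_{1,n}(a)$ by Proposition \ref{3.2}.

\begin{case}[B]
Assume $\sum\mu_i\geq p$.
\end{case}

Take a set of indices $I$ which is minimal with respect to inclusion among
those with $\mu_I:=\sum_{i\in I}\mu_i\geq p$. Then $j=|I|\geq 2$. Fix
$i\in I$. Removing from $I$ an element other than $i$, we get
$\mu_i+(j-2)\leq p-1$, i.e.\ $a_i\geq j-2$. Removing $i$ itself, we get
$\mu_I\leq p-1+\mu_i\leq 2p-j$. Therefore the integer $b=\mu_I+j-p-2$
satisfies
\[ j-2\leq b\leq p-2, \qquad b+\sum_{i\in I}a_i=(j-1)p-2. \]
By Corollary \ref{4.2}, the stack $\TT_{0,j+1}((a_i)_{i\in I},b)$ is
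nonempty. The type $((a_i)_{i\notin I},p-2-b)$ has length $n-j+1<n$, and its
sum is divisible by $p$. By induction, it is the type of a Tango structure
on a stable curve of genus one. Gluing these two curves by Proposition
\ref{3.2}, we obtain a point of $\TT_{1,n}(a)$.
\vskip 2mm
Now assume $g\geq 2$. Append $g-1$ entries equal to $p-2$ to the type $a$.
The sum of the new type is divisible by $p$, so it is the type of a Tango
structure on a stable curve of genus one. At each of the $g-1$ new marked
points, attach a curve belonging to the nonempty stack $\TT_{1,1}(0)$. By
Proposition \ref{3.2}, the result belongs to $\TT_{g,n}(a)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{1.2}]
The number is zero unless $D+\sum d_i=3g-3+n$, so we assume this equality.
By Theorem \ref{4.1}, we have
\[ \langle\tau_{d_1,a_1}\cdots\tau_{d_n,a_n}\rangle_g
=p^{-D}\int_{\TT_{g,n}(a)}\rho^*(\psi_1^{d_1}\cdots\psi_n^{d_n}). \]
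Each irreducible component of $\TT_{g,n}(a)$ contributes a positive multiple
of $\psi_1^{d_1}\cdots\psi_n^{d_n}\cdot Z$, where $Z$ is its image in the
coarse moduli space. By Proposition \ref{3.1} and Theorem \ref{3.4}, $Z$ has
dimension $\sum d_i$ and is not contained in the boundary. By Theorem
\ref{2.4}, each $\psi_i$ is nef and big on $Z$, hence is the sum of an ample
class and an effective class. Replacing the factors by these ample classes
one at a time does not increase the intersection number, since the other
factors are nef. Hence each contribution is strictly positive, and the sum
is nonnegative.

If $g\geq 1$, then there is at least one component by Theorem \ref{4.4},
because $D$ is an integer. This completes the proof.
\end{proof}

Recall from \cite{ta} that the Tango invariant $n(C)$ of a smooth projective
curve $C$ is the maximum of $\deg[(df)/p]$ over all nonzero exact rational
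differentials $df$, where the brackets denote the round-down. Clearly
$n(C)\leq[(2g-2)/p]$. The case $p\mid g-1$ of the following corollary is
the theorem of \cite{ho}.

\begin{cor}\label{4.5}
For any $g\geq 2$, there is a smooth projective curve $C$ of genus $g$ with
$n(C)=[(2g-2)/p]$.
\end{cor}

\begin{proof}
Write $2g-2=pd+m$ with $0\leq m<p$. By Theorems \ref{4.4} and \ref{3.4},
$\TT_{g,m}(1,\dots,1)$ contains a smooth curve. By Lemma \ref{2.6}, this
curve has a rational function $f$ with $(df)=pL+x_1+\cdots+x_m$, where
$\deg L=d$.
\end{proof}

Theorem \ref{1.1} determines only the sum of the classes of the components
of $\TT_{g,n}(a)$. Corollary \ref{4.2} counts the components when the
dimension is zero, but we do not know their number in general.

\begin{prob}\label{4.6}
Assume that $g\geq 2$ and that $p$ divides $g-1$. Is $\TT_{g,0}$
irreducible?
\end{prob}

Finally, Theorem \ref{2.2} is a statement about cohomology, so our argument
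leaves the following refinement open.

\begin{prob}\label{4.7}
Does Theorem \ref{1.1} (i) hold in the rational Chow group of $\Mb_{g,n}$
over $k$, where Witten's class is defined by specialization from
characteristic zero?
\end{prob}

\end{document}
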